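\documentclass[a4paper,twoside,reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{exmp}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Regularizing effect for $2\times2$ systems]{\bf Regularizing effect for $2\times2$ systems of conservation laws under the Tartar condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study strictly hyperbolic systems of two conservation laws in which each wave speed is monotone along its rarefaction curves. For such systems, the Tartar condition is shown to be necessary and sufficient for the compactness of entropy solutions. This extends the theorem of DiPerna, which requires genuine nonlinearity. For the wave equation $v_t=u_x$, $u_t=\sigma(v)_x$, the flux only needs to be convex, so the speeds may jump on a dense set. We deduce the global existence of solutions for arbitrarily large data when the speeds stay away from zero. The proof replaces the asymptotic expansions of Lax by two families of exact entropies whose determinant has a sign everywhere.
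\end{abstract}

\tableofcontents

\section{Introduction}

We consider strictly hyperbolic systems of two conservation laws
\begin{equation}\label{cl}
U_t\ +\ f(U)_x\ =\ 0,\qquad U(0,x)\ =\ U_0(x),
\end{equation}
and in particular the nonlinear wave equation, or $p$-system,
\begin{equation}\label{wave}
v_t\ -\ u_x\ =\ 0,\qquad u_t\ -\ \sigma(v)_x\ =\ 0,\qquad U=(v,u).
\end{equation}
The question is how much nonlinearity, and how much smoothness of the flux, are needed to destroy the oscillations of $U_0$.

For a single equation, the answer is known. Bounded sets of entropy solutions are compact exactly when the flux is affine on no interval. This is the condition of Tartar \cite{Tartar}. For a uniformly convex flux, Lax and Oleinik \cite{Lax57,O} obtained a BV bound. Guelmame, Junca and Clamond \cite{GJC} proved a $\mathrm{BV}^\Phi$ bound for every strictly convex flux, even when the velocity is discontinuous. Thus, in the scalar case, convexity and the Tartar condition suffice.

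For systems, the known results ask for much more. The decay theory of Glimm and Lax \cite{GL} and the compactness theorem of DiPerna \cite{DP} assume that the flux is smooth and that the derivative of each speed along its rarefaction curves never vanishes. So do the recent results on uniqueness and traces \cite{BMV,CFK,Tal}. Serre \cite{Serre} studied which oscillations can survive when this assumption fails. For \eqref{wave}, DiPerna also treated one inflection point. Gripenberg \cite{Gr} and Chen, Li and Li \cite{CLL} allowed $\sigma''$ to vanish on larger sets, for $\sigma$ at least $\mathrm C^2$ and affine on no interval. Lin \cite{Lin} and Shearer \cite{Sh} treated unbounded solutions under conditions on the higher derivatives of $\sigma$. For systems with a Lipschitz flux, the Riemann problem is solved in \cite{CLT}, but we know of no compactness or existence theorem for general data.

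We prove here that convexity and the Tartar condition also suffice for $2\times2$ systems. This holds for smooth systems, however degenerate their nonlinearity is. It also holds for \eqref{wave} with no regularity of $\sigma$ beyond convexity, and this gives global solutions for large data.

The general scheme is that of \cite{Tartar,DP}. The use of entropies supported in half-planes comes from \cite{Serre}, see also \cite{PT,Sh}. The new point is that monotone speeds make the entropy equations preserve two different cones, one for each direction of propagation in the state space. The determinant of two entropies, one from each cone, has a sign at every state. No derivative of the speeds is involved.

Section \ref{sec2} contains the definitions and the two theorems. Section \ref{sec3} explains why the classical argument fails, and gives a counterexample. The two families of entropies are built in Section \ref{sec4} and applied to Young measures in Section \ref{sec5}. The theorems are proved in Section \ref{sec6}.

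\section{The main result}\label{sec2}

Let $\lambda_1<\lambda_2$ be the wave speeds and $(w,z)$ the Riemann invariants, so that $w_t+\lambda_1w_x=0$ and $z_t+\lambda_2z_x=0$ for smooth solutions. States are identified with their coordinates $(w,z)\in\Omega$. An \emph{entropy pair} is a locally Lipschitz function $P=(\eta,q)$ on $\Omega$ such that
\begin{equation}\label{pair}
q_w\ =\ \lambda_1\,\eta_w,\qquad q_z\ =\ \lambda_2\,\eta_z\qquad\text{a.e.}
\end{equation}

\begin{definition}{\bf[Convex fields, Tartar condition]}
The fields are convex if, after changing the signs of $w$ and $z$ if necessary, $\lambda_1$ is non-increasing in $w$ and $\lambda_2$ is non-increasing in $z$. The Tartar condition is
\begin{equation}\label{T}\tag{T}
\begin{gathered}
\lambda_1\text{ is constant on no non-trivial segment }\{z=\mathrm{const}\},\\
\lambda_2\text{ is constant on no non-trivial segment }\{w=\mathrm{const}\}.
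\end{gathered}
\end{equation}
\end{definition}

Two settings are treated together. Each comes with a class $\E$ of entropy pairs and a seminorm $[P]$.

\medskip\noindent{\bf (S) Smooth systems.}
The flux and the coordinates $(w,z)$ are smooth, $\Omega=[w_0,w_1]\times[z_0,z_1]$, and the fields are convex. The class $\E$ consists of the smooth pairs, and $[P]=\|\eta\|_{\mathrm C^2}$.

\medskip\noindent{\bf (W) The wave equation.}
The function $\sigma:\R\to\R$ is convex and $\sigma(0)=0$. With $W(v)=\int_0^v\sigma$, we assume
\begin{equation}\label{growth}
\inf\sigma'\ =\ c_0^2\ >\ 0,\qquad \sigma(v)\ =\ o(W(v))\quad\text{as }v\to+\infty.
\end{equation}
The second condition holds if $\sigma$ is globally Lipschitz or behaves like a power. The energy is $E(U)=\frac12u^2+W(v)$. Let $c$ be the square root of the left derivative of $\sigma$, and set
\[
h=\int_0^vc,\qquad w=u+h,\qquad z=u-h,\qquad \lambda_1=-c,\qquad\lambda_2=c,\qquad\Omega=\R^2.
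\]
We often regard $c$ as a left-continuous, non-decreasing function of $h$. The fields are convex, and \eqref{T} means that $\sigma$ is affine on no interval. The equations \eqref{pair} become
\begin{equation}\label{pairW}
\eta_h\ =\ -q_u/c,\qquad q_h\ =\ -c\,\eta_u.
\end{equation}
The class $\E$ consists of the pairs that are smooth in $u$ and such that $|\partial_u^j\eta|+|\partial_u^jq|/c$ is bounded for every $j\geqslant0$. We set $[P]=\sup(|\eta_{uu}|+|q_{uu}|/c)$. In the variables $(v,u)$, we have $\eta_{vv}=c^2\eta_{uu}$ and $\eta_{uv}=-q_{uu}$, hence
\begin{equation}\label{hess}
-[P]\,D^2E\ \leqslant\ D^2\eta\ \leqslant\ [P]\,D^2E.
\end{equation}

\begin{definition}{\bf[Finite entropy production]}
Let $O\subset\R^2$ be open and bounded, and let $M>0$. The set $\mathcal S(O,M)$ consists of the weak solutions $U$ on $O$ such that, for every $P\in\E$, the distribution $\eta(U)_t+q(U)_x$ is a measure of total mass at most $M[P]$. In the setting {\rm(W)}, we also require $\iint_OE(U)\leqslant M$.
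\end{definition}

\begin{remark}\label{entsol}
Suppose that the system has a uniformly convex entropy $E$, as is the case in {\rm(W)}. Let $U$ be a bounded entropy solution of \eqref{cl}, that is, $\eta(U)_t+q(U)_x\leqslant0$ whenever $D^2\eta\geqslant0$. Apply this to $C[P]E\pm\eta$, and test the inequality for $E$ against a cut-off function. This shows that $U\in\mathcal S(O,M)$ for every $O\Subset\,]0,\infty[\,\times\R$, where $M$ depends only on the system, on $O$ and on $\|U\|_\infty$.
\end{remark}

\begin{theorem}{\bf[Regularizing effect]}\label{th1}
In each of the settings {\rm(S)} and {\rm(W)}, the Tartar condition \eqref{T} holds if and only if all the sets $\mathcal S(O,M)$ are relatively compact in $\mathrm L^1_\loc(O)$. In that case, for every compact $K\subset O$, there is a function $\varpi$ with $\varpi(0^+)=0$ such that
\begin{equation}\label{modulus}
\iint_K|U(t+s,x+y)-U(t,x)|\,\dd t\,\dd x\ \leqslant\ \varpi(|s|+|y|)
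\end{equation}
for all $U\in\mathcal S(O,M)$ and all $(s,y)$ such that $K+(s,y)\subset O$.
\end{theorem}

The existence theorem uses the viscous system
\begin{equation}\label{visc}
v_t-u_x\ =\ \varepsilon\,v_{xx},\qquad u_t-\sigma(v)_x\ =\ \varepsilon\,u_{xx}.
\end{equation}

\begin{theorem}{\bf[Global existence]}\label{th2}
In the setting {\rm(W)}, assume that $E(U_0)\in\mathrm L^1(\R)$ or that $U_0\in\mathrm L^\infty(\R)$.
\begin{itemize}
\item[(i)] Suppose that $\sigma$ is affine on no interval. Then a sequence of solutions of \eqref{visc}, with $\varepsilon\to0$, converges in $\mathrm L^p_\loc([0,\infty[\,\times\R)$, for all $p<2$, to a weak solution $U$ of \eqref{wave} with datum $U_0$. For every bounded open set $O\subset\,]0,\infty[\,\times\R$, this solution belongs to some $\mathcal S(O,M)$. Moreover,
\begin{equation}\label{entineq}
\iint\big[\eta(U)\,\vartheta_t+q(U)\,\vartheta_x\big]\dd t\,\dd x\ +\ \int\eta(U_0)\,\vartheta(0,x)\,\dd x\ \geqslant\ 0
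\end{equation}
for all test functions $\vartheta\geqslant0$ and all entropy pairs such that $\eta$ is convex and $(\eta_u,q_u)\in\E$.
\item[(ii)] Suppose that $\sigma$ is globally Lipschitz and has no corner between two intervals on which it is affine. For instance, $\sigma$ may be of class $\mathrm C^1$. Then a sequence of solutions of \eqref{visc}, with $\varepsilon\to0$, converges weakly to a weak solution $U$ of \eqref{wave} with datum $U_0$.
\end{itemize}
In both cases, $\int E(U(t,x))\,\dd x\leqslant\int E(U_0)\,\dd x$ for almost all $t>0$.
\end{theorem}

\begin{remark}{\bf[Gas dynamics]}
The change $U\to-U$ turns a concave $\sigma$ into a convex one. Moreover, a strictly convex law on a compact interval, with slopes bounded above and away from zero, extends to a law satisfying \eqref{growth} and \eqref{T}. Hence Theorem \ref{th1} applies to the bounded entropy solutions of isentropic gas dynamics in Lagrangian coordinates, away from the vacuum, for any strictly convex and decreasing pressure.
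\end{remark}

\begin{remark}{\bf[Periodic solutions]}
Assume \eqref{T}, and let $U$ be as in Remark \ref{entsol} and $1$-periodic in $x$, with mean $\bar U$. As $T\to\infty$, the solutions $U(Tt,Tx)$ converge weakly to $\bar U$, hence strongly by Theorem \ref{th1}. Thus $T^{-1}\int_T^{2T}\!\int_0^1|U-\bar U|\,\dd x\,\dd t\to0$. This scaling argument is due to Chen and Frid \cite{CF}.
\end{remark}

\begin{remark}{\bf[What is not proved]}
The modulus $\varpi$ is obtained by compactness and is not explicit, so \eqref{modulus} is weaker than the scalar estimate of \cite{GJC}. Uniqueness is not addressed. The vacuum, where $\lambda_1=\lambda_2$, is excluded, and so are inflection points.
\end{remark}

\section{Notes on degenerate or discontinuous wave speeds}\label{sec3}

The proof of DiPerna uses the entropies of Lax \cite{Lax71}, of the form $e^{kw}(V_0+V_1/k+\cdots)$ with $|k|\to\infty$. The determinant of two of them is governed, at order $1/k$, by $\partial_w\lambda_1$. One concludes that a Young measure can oscillate only if $\partial_w\lambda_1$ or $\partial_z\lambda_2$ vanishes somewhere. Under \eqref{T} alone, this is no contradiction. For a Lipschitz flux, the expansion itself is lost. A typical case, adapted from \cite{GJC}, is
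\[
\sigma'(v)\ =\ 1\ +\ \sum_{n:\ r_n<v}2^{-n},
\]
where $(r_n)_{n\geqslant1}$ enumerates the rational numbers. The speeds jump on a dense set and their pointwise derivative vanishes almost everywhere. Both theorems apply to this law.

For a scalar equation, the flux is weakly continuous along entropy solutions even when \eqref{T} fails \cite{Tartar}. This is no longer true for \eqref{wave}. The next example, in the spirit of the periodic solutions of Greenberg and Rascle \cite{GR}, shows that the assumption on corners in Theorem \ref{th2} (ii) is exactly what weak continuity requires.

\begin{exmp}{\bf[A corner between two affine pieces]}
Let $\sigma(v)=c_\pm^2v$ for small $\pm v\geqslant0$, with $0<c_-<c_+$. Set $\ell=c_++c_-$, and let $\Gamma$ be the lattice generated by $(t,x)=(2,\pm\ell)$. For a small $L>0$, define
\begin{align*}
U&=(L/c_+,0)&&\text{on }\{|t|+|x|/c_+<1\}+\Gamma,\\
U&=(-L/c_-,0)&&\text{on }\{|t|+|x-\ell|/c_-<1\}+\Gamma.
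\end{align*}
The rest of the plane is made of the translates by $\Gamma$ of two parallelograms. The first has vertices $(0,c_+)$, $(1,\ell)$, $(2,c_-)$, $(1,0)$, and there $U=(0,-L)$. The second is its image under $x\to-x$, and there $U=(0,L)$.

Each jump is a contact discontinuity of speed $\pm c_+$ or $\pm c_-$, whose two states lie in one affine piece of $\sigma$. So $U$ is a weak solution which conserves all the entropies. The mean of $v$ is $0$, while the mean of $\sigma(v)$ is $L(c_+-c_-)/2$. Therefore $v(nt,nx)\rightharpoonup0$, but $\sigma(v(nt,nx))\not\rightharpoonup\sigma(0)$.
\end{exmp}

We avoid expansions altogether. Let $\Delta=\lambda_2-\lambda_1$, and attach to each pair $P=(\eta,q)$ the two amplitudes
\begin{equation}\label{amp}
A\ =\ \lambda_2\,\eta-q,\qquad B\ =\ q-\lambda_1\,\eta.
\end{equation}
Then $A+B=\Delta\,\eta$, and the determinant of two pairs is
\begin{equation}\label{det}
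P\wedge P'\ :=\ \eta\,q'-\eta'q\ =\ \frac{A\,B'-A'B}{\Delta}.
\end{equation}
When the fields are convex, the cone $\{A\geqslant0,\ B\geqslant0\}$ is preserved as $w$ increases and $z$ decreases. The cone $\{A\geqslant0,\ B\leqslant0\}$ is preserved in the opposite direction. If $P$ lies in the second cone and $P'$ in the first, both terms of \eqref{det} are non-negative. Positivity in the first direction is closely related to the propagation of convexity of entropies \cite{Daf} and, for \eqref{wave}, to the telegraph process \cite{Kac}.

\section{Forward and backward entropies}\label{sec4}

A pair is called \emph{positive} at a state if $A\geqslant0$ and $B\geqslant0$ there. By \eqref{det}, two positive pairs satisfy
\begin{equation}\label{detbound}
|P\wedge P'|\ \leqslant\ \Delta\,\eta\,\eta'.
\end{equation}
For each $z$, let $\mu_z$ be the non-negative Stieltjes measure of $w\mapsto-\lambda_1(w,z)$.

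\begin{proposition}{\bf[Two families of entropies]}\label{prop:ent}
In each of the settings {\rm(S)} and {\rm(W)}, there are $\kappa>0$, an increasing sequence of closed sets $\Omega_n$ with union $\Omega$, and a positive pair $P_0\in\E$ with $B\geqslant\kappa$, such that the following holds. For every non-negative $\psi\in\mathrm C_c^\infty(\R)$, there is a pair $F_\psi\in\E$ such that
\begin{itemize}
\item[(F1)] $A\geqslant\kappa\,\psi(w)$, $B\geqslant0$ and $\eta\leqslant\kappa^{-1}\max\psi$ on $\Omega$;
\item[(F2)] $F_\psi=0$ on $\{w\leqslant\xi\}$ if $\psi=0$ on $]-\infty,\xi]$;
\item[(F3)] $B(w,z)=\int_{w'<w}\eta(w',z)\,\dd\mu_z(w')$.
\end{itemize}
There are also pairs $G^n_\psi\in\E$ such that
\begin{itemize}
\item[(G1)] $A\geqslant\kappa\,\psi(w)$ and $B\leqslant0$ on $\Omega_n$;
\item[(G2)] $G^n_\psi=0$ on $\Omega_n\cap\{w\geqslant\xi\}$ if $\psi=0$ on $[\xi,\infty[$;
\item[(G3)] outside $\Omega_n$, $G^n_\psi$ is positive and $\eta\leqslant\max\psi$.
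\end{itemize}
\end{proposition}

\subsection{Smooth systems}

Take $\Omega_n=\Omega$, so that (G3) is void. Set $k_1=-\partial_w\lambda_1/\Delta\geqslant0$ and $k_2=-\partial_z\lambda_2/\Delta\geqslant0$. By \eqref{amp}, the equations \eqref{pair} are equivalent to
\begin{equation}\label{goursat}
B_w\ =\ k_1\,(A+B),\qquad -A_z\ =\ k_2\,(A+B).
\end{equation}
Given smooth values of $A$ on a side $\{z=\mathrm{const}\}$ of $\Omega$, and of $B$ on a side $\{w=\mathrm{const}\}$, this Goursat problem has a unique smooth solution. It is the limit of the Picard iterates and is bounded by a constant times the data.

For $F_\psi$, prescribe $A=\psi$ on $\{z=z_1\}$ and $B=0$ on $\{w=w_0\}$, so that
\[
A=\psi(w)+\int_z^{z_1}k_2\,(A+B)\,\dd z',\qquad B=\int_{w_0}^wk_1\,(A+B)\,\dd w'.
\]
The iterates starting from $0$ are non-negative, and they vanish on $\{w\leqslant\xi\}$ if $\psi$ does. This gives (F1)--(F3). The pair $P_0$ is obtained in the same way, with both data equal to $1$.

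For $G^n_\psi$, prescribe $A=\psi$ on $\{z=z_0\}$ and $B=0$ on $\{w=w_1\}$. With $\tilde B=-B$, the system \eqref{goursat} reads
\[
A_z+k_2\,A\ =\ k_2\,\tilde B,\qquad -\tilde B_w+k_1\,\tilde B\ =\ k_1\,A.
\]
Integrate the first equation from $z_0$ and the second from $w_1$, using integrating factors. The resulting integral equations have non-negative kernels. Hence $\tilde B\geqslant0$ and $A\geqslant\psi(w)\exp(-\int_{z_0}^zk_2\,\dd z')$. The iterates vanish on $\{w\geqslant\xi\}$ if $\psi$ does. This gives (G1) and (G2). \qed

\subsection{The wave equation with a Lipschitz flux}

We work in the variables $(h,u)$, with $A=c\eta-q$ and $B=c\eta+q$. Take $\Omega_n=\{h\leqslant n\}$, $P_0=(1,0)$ and $\kappa=\min(1,c_0)$. We use the product rule
\begin{equation}\label{product}
\dd(g_1g_2)\ =\ g_1^+\,\dd g_2\ +\ g_2\,\dd g_1,
\end{equation}
valid for left-continuous functions of locally bounded variation, where $g_1^+$ is the right limit of $g_1$.

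\medskip\noindent\emph{Forward construction.}
Fix $H\in[-\infty,\infty[$, with $c(-\infty)=c_0$. For $h\geqslant H$, consider the equations
\begin{equation}\label{forward}
\begin{aligned}
A(h,u)\ &=\ 2\,c(H)\,\psi(u+h)+\int_{H\leqslant y<h}\eta(y,u+h-y)\,\dd c(y),\\
B(h,u)\ &=\ \int_{H\leqslant y<h}\eta(y,u-h+y)\,\dd c(y),\\
2\,c(h)\,\eta\ &=\ A+B.
\end{aligned}
\end{equation}
The measure $\dd c$ has mass $c(h)-c(H)$ on the range of integration. So \eqref{forward} expresses $\eta(h,u)$ as a convex combination of $\psi(u+h)$ and of values of $\eta$, where $\psi$ has weight $c(H)/c(h)$. For any finite $H'>H$, it is therefore a contraction on the bounded Borel functions on $\{H\leqslant h\leqslant H'\}$. The solution satisfies $0\leqslant\eta\leqslant\max\psi$, and $A,B\geqslant0$.

The equations commute with $\partial_u$. Hence $\eta$ is smooth in $u$ and, with $q=(B-A)/2$,
\[
|\partial_u^j\eta|\ \leqslant\ \max|\psi^{(j)}|,\qquad|\partial_u^jq|\ \leqslant\ c\,\max|\psi^{(j)}|.
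\]
For fixed $u$, the Fubini theorem gives, as measures in $h$,
\[
\dd A=A_u\,\dd h+\eta\,\dd c,\qquad\dd B=-B_u\,\dd h+\eta\,\dd c.
\]
Taking the difference and the sum,
\[
\dd q\ =\ -c\,\eta_u\,\dd h,\qquad\dd(c\,\eta)\ =\ -q_u\,\dd h+\eta\,\dd c.
\]
By \eqref{product}, the second relation means $c^+\dd\eta=-q_u\,\dd h$. Thus $(\eta,q)$ is locally Lipschitz and satisfies \eqref{pairW}.

Let $F_\psi$ be the pair obtained for $H=-\infty$. Property (F1) is clear. The points $(y,u-h+y)$ have the same coordinate $z$ as $(h,u)$, so the formula for $B$ is (F3). The points appearing in the two integrals have first Riemann invariant $w$ or $w-2(h-y)\leqslant w$. So the iteration preserves the property of vanishing on $\{w\leqslant\xi\}$ when $\psi$ has it, and (F2) follows.

\medskip\noindent\emph{Backward construction.}
Let $m=-\dd(1/c)$, a non-negative measure. For $h\leqslant n$, consider the equations
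\begin{equation}\label{backward}
\begin{aligned}
\hat A(h,u)\ &=\ 2\,\psi(u+h)+\int_{h\leqslant y<n}\theta(y,u+h-y)\,\dd m(y),\\
\hat B(h,u)\ &=\ \int_{h\leqslant y<n}\theta(y,u-h+y)\,\dd m(y),\\
2\,\theta/c(h)\ &=\ \hat A+\hat B.
\end{aligned}
\end{equation}
Since $c(h)\,m([h,n[)=1-c(h)/c(n)\leqslant1-c_0/c(n)$, this is again a contraction, now for $\theta$. The solution is non-negative, and $|\partial_u^j\theta|\leqslant c(n)\max|\psi^{(j)}|$.

Set $q=-\theta$ and $\eta=(\hat A-\hat B)/2$. All the $u$-derivatives of $\eta$ and $q$ are bounded. As before,
\[
\dd\hat A=\hat A_u\,\dd h-\theta\,\dd m,\qquad\dd\hat B=-\hat B_u\,\dd h-\theta\,\dd m,
\]
and therefore
\[
\dd\eta\ =\ (\theta_u/c)\,\dd h,\qquad\dd(\theta/c)\ =\ \eta_u\,\dd h+\theta\,\dd(1/c).
\]
With \eqref{product}, this gives \eqref{pairW}. The amplitudes are $A=c\hat A\geqslant2c_0\psi(w)$ and $B=-c\hat B\leqslant0$, which is (G1). The points appearing in the integrals now have first Riemann invariant at least $w$, which gives (G2).

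At $h=n$, we have $\eta=\psi(u+n)$ and $q=-c(n)\,\psi(u+n)$. The solution of \eqref{forward} with $H=n$ takes the same values there. We use it to extend the pair to $h>n$. The result is a pair $G^n_\psi\in\E$ satisfying (G3). \qed

\section{Reduction of Young measures}\label{sec5}

In this section, $\nu$ is a probability measure on $\Omega$, and $\av{g}=\int g\,\dd\nu$. We assume that $\av\Delta<\infty$ and that the commutation relation holds:
\begin{equation}\label{comm}
\av{P\wedge P'}\ =\ \av P\wedge\av{P'}\qquad\text{for all }P,P'\in\E.
\end{equation}
We denote by $w^-\leqslant w^+$ and $z^-\leqslant z^+$ the infimum and supremum of $w$ and $z$ on the support of $\nu$. They may be infinite.

\begin{proposition}{\bf[Oscillations require constant speeds]}\label{prop:red}
For $\nu$-almost every $(w,z)$, the function $\lambda_1(\cdot,z)$ is constant on $]w^-,w[$, and the function $\lambda_2(w,\cdot)$ is constant on $]z,z^+[$.
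\end{proposition}

\begin{proof}
The change $x\to-x$ replaces $(w,z)$ by $(-z,-w)$, $(\lambda_1,\lambda_2)$ by $(-\lambda_2,-\lambda_1)$ and $q$ by $-q$. It preserves both settings; in (W), it amounts to $u\to-u$. It also preserves \eqref{comm} and exchanges the two assertions. So we only prove the first one, and we may assume $w^-<w^+$.

All the functions $\varphi,\psi$ below are non-negative and belong to $\mathrm C^\infty_c(\R)$. The amplitudes of $F_\psi$ are written $A_\psi$, $B_\psi$.

Let $P\in\E$ be positive, with second amplitude $B_P$. By (G3) and \eqref{detbound}, the integral of $|G^n_\varphi\wedge P|$ over $\Omega\setminus\Omega_n$ is at most $C\int_{\Omega\setminus\Omega_n}\Delta\,\dd\nu$, which tends to $0$. Hence, by \eqref{comm}, \eqref{det} and (G1), as $n\to\infty$,
\begin{equation}\label{key}
\av{G^n_\varphi}\wedge\av P\ =\ \int_{\Omega_n}G^n_\varphi\wedge P\,\dd\nu+o(1)\ \geqslant\ \kappa\int_{\Omega_n}\frac{\varphi(w)\,B_P}{\Delta}\,\dd\nu+o(1).
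\end{equation}
Taking $P=P_0$ gives
\begin{equation}\label{nonzero}
\liminf_{n\to\infty}|\av{G^n_\varphi}|\ >\ 0\qquad\text{if }\av{\varphi(w)}>0.
\end{equation}
If the support of $\varphi$ lies to the left of the support of $\psi$, then $G^n_\varphi\wedge F_\psi=0$ on $\Omega_n$, by (F2) and (G2). The equality in \eqref{key} then gives
\begin{equation}\label{disjoint}
\av{G^n_\varphi}\wedge\av{F_\psi}\ \longrightarrow\ 0.
\end{equation}

We call $\psi$ \emph{admissible} if it is supported in $]w^-,\infty[$ and $\av{\psi(w)}>0$. In that case $\av{F_\psi}\neq0$, since its first component is positive by (F1).

\medskip\noindent\emph{Step 1. The vectors $\av{F_\psi}$, for $\psi$ admissible, are all parallel.}
Let $\psi$ and $\psi'$ be admissible. By the definition of $w^-$, there is $\varphi$ supported to the left of both, with $\av{\varphi(w)}>0$. If $\av{F_\psi}$ and $\av{F_{\psi'}}$ were linearly independent, \eqref{disjoint} would imply $\av{G^n_\varphi}\to0$. This contradicts \eqref{nonzero}.

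\medskip\noindent\emph{Step 2. If $\psi$ is admissible, then $B_\psi=0$ $\nu$-a.e.\ on $\{w<w^+\}$.}
Let $\varphi$ be supported in $]-\infty,w^+[$. There is an admissible $\psi'$ supported to the right of $\varphi$. By Step 1, $\av{F_\psi}$ is a multiple of $\av{F_{\psi'}}$. So \eqref{disjoint} holds for $\varphi$ and $\psi$, although their supports may overlap. Then \eqref{key}, with $P=F_\psi$, and monotone convergence give $\av{\varphi(w)B_\psi/\Delta}=0$. The claim follows since $\varphi$ is arbitrary.

\medskip\noindent\emph{Step 3. If $\psi$ is admissible, then $B_\psi=0$ $\nu$-a.e.\ on $\{w=w^+\}$.}
We may assume that $w^+$ is finite and that this line has positive measure. Choose $\chi_\delta$ supported in $[w^+-\delta,w^++\delta]$, with $0\leqslant\chi_\delta\leqslant1$ and $\chi_\delta(w^+)=1$. For small $\delta$, it is admissible, so $\av{F_{\chi_\delta}\wedge F_\psi}=0$ by Step 1 and \eqref{comm}. Using \eqref{det} and (F1), we obtain
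\[
\kappa\int_{\{w=w^+\}}\frac{B_\psi}{\Delta}\,\dd\nu\ \leqslant\ \Big\langle\frac{A_{\chi_\delta}B_\psi}{\Delta}\Big\rangle\ =\ \Big\langle\frac{A_\psi B_{\chi_\delta}}{\Delta}\Big\rangle\ \leqslant\ \frac{\max\psi}{\kappa}\,\av{B_{\chi_\delta}}.
\]
By (F1), $0\leqslant B_{\chi_\delta}\leqslant\Delta/\kappa$. By (F1)--(F3), for $w\leqslant w^+$,
\[
B_{\chi_\delta}(w,z)\ \leqslant\ \kappa^{-1}\,\mu_z\big(\,]w^+-\delta,w^+[\,\big).
\]
The interval is open, so this tends to $0$ with $\delta$, even if $\mu_z$ has atoms. Dominated convergence gives $\av{B_{\chi_\delta}}\to0$, which proves the claim.

\medskip\noindent\emph{Step 4. Conclusion.}
Choose a sequence of admissible $\psi_j$ such that the sets $\{\psi_j>0\}$ cover $]w^-,\infty[$. For $\nu$-almost every $(w,z)$ and every $j$, Steps 2 and 3, (F3) and (F1) give
\[
0\ =\ B_{\psi_j}(w,z)\ \geqslant\ \kappa\int_{w'<w}\frac{\psi_j(w')}{\Delta(w',z)}\,\dd\mu_z(w').
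\]
Hence $\mu_z(\,]w^-,w[\,)=0$.
\end{proof}

Under \eqref{T}, the two intervals of Proposition \ref{prop:red} must be empty. Thus $w=w^-$ and $z=z^+$ almost everywhere, and we get the following.

\begin{corollary}\label{cor:dirac}
If \eqref{T} holds, then $\nu$ is a Dirac mass.
\end{corollary}

Without \eqref{T}, the only obstruction to weak continuity is the one found in Section \ref{sec3}.

\begin{corollary}\label{cor:affine}
In the setting {\rm(W)}, let $\sigma$ be as in Theorem \ref{th2} {\rm(ii)}. Then $\sigma$ is affine on the convex hull of the values taken by $v$ on the support of $\nu$.
\end{corollary}

\begin{proof}
Let $h^-<h^+$ be the infimum and supremum of $h$ on the support; there is nothing to prove if they coincide. By Proposition \ref{prop:red}, for almost every state, $c$ is constant on each of the intervals
\[
]\tfrac12(w^--z),\,h[\qquad\text{and}\qquad]\tfrac12(w-z^+),\,h[\,.
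\]
Since $\frac12(w^--z^+)\leqslant h^-$, one of the two left endpoints is at most $\frac12(h+h^-)$. Now let $h$ tend to $h^+$. If $h^-=-\infty$, we find that $c$ is constant on $]h^-,h^+[$. If both bounds are finite, $c$ is constant on $]\bar h,h^+[$, where $\bar h=\frac12(h^-+h^+)$.

Since $c$ is bounded, the left-continuous version of $\tilde c(h)=1/c(-h)$ defines another system of type (W). By \eqref{pairW}, the formula
\[
(\tilde\eta,\tilde q)(h,u)\ =\ (q,\eta)(-h,-u)
\]
maps $\E$ onto the corresponding class for $\tilde c$. So the image of $\nu$ under $(h,u)\to(-h,-u)$ satisfies \eqref{comm} for $\tilde c$, and the first paragraph applies to it. If $h^+=+\infty$, we find that $c$ is constant on $]h^-,h^+[$. If both bounds are finite, $c$ is constant on $]h^-,\bar h[$.

In the finite case, a jump of $c$ at $\bar h$ would be a corner between two affine pieces. Hence $c$ is constant on $]h^-,h^+[$ in all cases.
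\end{proof}

\section{Compactness and existence}\label{sec6}

\subsection{The commutation relation}

In the setting (W), $E$ controls $|U|^2$, and
\begin{equation}\label{small}
|\sigma(v)|+|h|+c^2+c\,|u|\ =\ o(E(U))\qquad\text{as }|U|\to\infty.
\end{equation}
Indeed, \eqref{growth} says that $W'/W\to0$ at $+\infty$, so $W(v+1)\leqslant2W(v)$ for large $v$. Then $c(v)^2\leqslant\sigma(v+1)=o(W(v))$. For $v\leqslant0$, $c$ is bounded. Finally, $|h|\leqslant|v|+|\sigma(v)|$. In the setting (S), all the growth conditions below are void.

We use the div-curl lemma in the form given in \cite{CDM}. Let $X_n\rightharpoonup X$ and $Y_n\rightharpoonup Y$ in $\mathrm L^2$ on a disc. Suppose that $\operatorname{div}X_n$ and $\operatorname{curl}Y_n$ are relatively compact in $\mathrm W^{-1,1}$, and that $X_n\cdot Y_n$ is equi-integrable. Then $X_n\cdot Y_n\to X\cdot Y$ in the sense of distributions.

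\begin{proposition}\label{prop:cc}
Let $U_n:O\to\Omega$ be measurable, with $E(U_n)$ bounded in $\mathrm L^1(O)$ in the setting {\rm(W)}. Suppose that $\eta(U_n)_t+q(U_n)_x$ is relatively compact in $\mathrm W^{-1,1}_\loc(O)$ for every $P\in\E$. Then a subsequence converges weakly to some $U$, and:
\begin{itemize}
\item[(a)] under \eqref{T}, $g(U_n)\to g(U)$ in $\mathrm L^1(O)$ for every continuous $g=o(E)$;
\item[(b)] under the assumptions of Theorem \ref{th2} {\rm(ii)}, $\sigma(v_n)\rightharpoonup\sigma(v)$.
\end{itemize}
\end{proposition}

\begin{proof}
A subsequence generates a Young measure $\nu_{t,x}$. It represents the weak limit of $g(U_n)$ for every continuous $g=o(E)$, and $\av E<\infty$ almost everywhere. In particular, $\av\Delta<\infty$ almost everywhere.

Let $P,P'\in\E$, and set $X_n=(\eta,q)(U_n)$ and $Y_n=(q',-\eta')(U_n)$. These fields and their scalar product $(P\wedge P')(U_n)$ are bounded by $C(1+\Delta(U_n))$. By \eqref{small}, they are bounded in $\mathrm L^2$. The div-curl lemma gives \eqref{comm} for $P$ and $P'$, at almost every point.

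The exceptional set can be chosen independent of the pairs. Indeed, the elements of $\E$ are continuous and are $o(\sqrt E)$. So $\E$ is separable for the norm $\sup|P|/\sqrt{1+E}$, or for the uniform norm in (S). Both sides of \eqref{comm} are continuous for this norm.

Under \eqref{T}, Corollary \ref{cor:dirac} shows that $U_n$ converges in measure, and (a) follows by equi-integrability. In case (b), Corollary \ref{cor:affine} gives $\av{\sigma(v)}=\sigma(\av v)$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{th1}.}
Bounded sets of measures are relatively compact in $\mathrm W^{-1,1}_\loc$. So, under \eqref{T}, Proposition \ref{prop:cc} (a) applies to every sequence of $\mathcal S(O,M)$ and gives convergence in $\mathrm L^1(O)$. Estimate \eqref{modulus} follows from the Kolmogorov--Riesz theorem.

Conversely, suppose that $\lambda_1$ equals a constant $\lambda$ on a segment $\{z=z_*,\ |w-w_*|\leqslant\delta\}$. The case of $\lambda_2$ is similar. The functions
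\[
z=z_*,\qquad w=w_*+\delta\sin(n(x-\lambda t))
\]
define uniformly bounded solutions with no entropy production. They have no strongly convergent subsequence. \qed

\subsection{The viscous system}

From now on, we are in the setting (W).

\begin{lemma}\label{lem:visc}
Let $\varepsilon>0$, and consider a datum in $\mathrm H^1(\R)$ such that $w\leqslant R$ and $z\geqslant-R$, where $R>0$. Then \eqref{visc} has a global solution
\[
U\in\mathrm C([0,\infty[;\mathrm H^1)\cap\mathrm L^2_\loc([0,\infty[;\mathrm H^2)
\]
satisfying the same two bounds. For every entropy pair which is smooth in $u$,
\begin{equation}\label{viscid}
\eta(U)_t+q(U)_x\ =\ \varepsilon\,\eta(U)_{xx}-\varepsilon\big[\eta_{uu}\,(c^2v_x^2+u_x^2)-2\,q_{uu}\,v_x\,u_x\big].
\end{equation}
\end{lemma}

\begin{proof}
Replace $\sigma$ by a tangent line on $\{h\geqslant R+1\}$. The flux becomes globally Lipschitz, and the Duhamel formula gives a global solution with the stated regularity.

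The functions $q$, $\eta_u$ and $\eta_v$ are locally Lipschitz. By \eqref{pairW}, the only discontinuous factor in their derivatives is $c^2$. It is continuous outside a countable set $N$, and $v_x=0$ almost everywhere on $\{v\in N\}$. So the chain rule holds, as one sees by mollifying $c^2$. This gives \eqref{viscid} for the modified law.

Take $\psi$ supported in $[R,R+1]$ and positive inside. Integrate $F_\psi$ twice in $u$, starting from $-\infty$. By (F1) and (F2), this gives an entropy pair such that $\eta=0$ on $\{w\leqslant R\}$, $\eta>0$ on $\{w>R\}$, and $|q_{uu}|\leqslant c\,\eta_{uu}$. The bracket in \eqref{viscid} is then non-negative. So $\int\eta(U)\,\dd x$ is non-increasing, and it is zero at $t=0$. Hence $w\leqslant R$. By symmetry, $z\geqslant-R$. Thus $h\leqslant R$, and the modification of $\sigma$ plays no role.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{th2}.}
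If $E(U_0)$ is integrable, let $U_0^\varepsilon$ be a mollification of $U_0$. Otherwise, mollify $U_0\mathbf 1_{\{|x|<1/\varepsilon\}}$. In both cases, $U_0^\varepsilon\in\mathrm H^1$ and $U_0^\varepsilon\to U_0$ in $\mathrm L^2_\loc$. Let $U^\varepsilon$ be given by Lemma \ref{lem:visc}, for $\varepsilon\leqslant1$, and set $\mathcal D^\varepsilon=\varepsilon(c^2v_x^2+u_x^2)$. For the energy, \eqref{viscid} reads
\begin{equation}\label{energy}
E(U^\varepsilon)_t-\big(u^\varepsilon\sigma(v^\varepsilon)\big)_x\ =\ \varepsilon\,E(U^\varepsilon)_{xx}-\mathcal D^\varepsilon.
\end{equation}

For data of finite energy, integration and the Jensen inequality give
\begin{equation}\label{energy2}
\int E(U^\varepsilon(t,x))\,\dd x+\int_0^t\!\!\int\mathcal D^\varepsilon\,\dd x\,\dd s\ \leqslant\ \int E(U_0)\,\dd x.
\end{equation}
For bounded data, $R$ does not depend on $\varepsilon$. Then $c(v^\varepsilon)$ is uniformly bounded and $|u^\varepsilon\sigma(v^\varepsilon)|\leqslant CE(U^\varepsilon)$. We multiply \eqref{energy} by $\exp(-\sqrt{1+x^2})$ and apply the Gronwall lemma. In both cases, $E(U^\varepsilon)$ and $\mathcal D^\varepsilon$ are bounded in $\mathrm L^1$ on each bounded subset of $[0,\infty[\,\times\R$.

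Let $P\in\E$. Since $\eta_v=-q_u$, we have
\[
|\varepsilon\,\eta(U^\varepsilon)_x|\ \leqslant\ C\varepsilon\,(c\,|v_x|+|u_x|)\ \leqslant\ C\sqrt{2\varepsilon\mathcal D^\varepsilon}.
\]
So the first term on the right of \eqref{viscid} tends to $0$ in $\mathrm H^{-1}_\loc$. By \eqref{hess}, the second term is bounded in absolute value by $[P]\mathcal D^\varepsilon$. Proposition \ref{prop:cc} therefore applies on every bounded open subset of $]0,\infty[\,\times\R$, and a diagonal argument gives a limit $U$.

In both cases (i) and (ii), $U^\varepsilon\rightharpoonup U$ and $\sigma(v^\varepsilon)\rightharpoonup\sigma(v)$ in $\mathrm L^1_\loc([0,\infty[\,\times\R)$. Passing to the limit in the weak form of \eqref{visc} shows that $U$ solves \eqref{wave} with datum $U_0$. The energy inequality follows from \eqref{energy2} and the convexity of $E$.

In case (i), the convergence is strong in $\mathrm L^p_\loc$ for $p<2$, by Proposition \ref{prop:cc} (a). Passing to the limit in \eqref{viscid} shows that $U\in\mathcal S(O,M)$, where $M$ bounds the integrals of $E(U^\varepsilon)$ and $\mathcal D^\varepsilon$ over $O$.

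Finally, let $\eta$ be convex, with $(\eta_u,q_u)\in\E$. By \eqref{pairW},
\[
|\eta|\ \leqslant\ C(1+|u|+|h|),\qquad|q|\ \leqslant\ C(1+|\sigma(v)|+c\,|u|),
\]
so both functions are $o(E)$ by \eqref{small}. The bracket in \eqref{viscid} is non-negative, hence $\eta(U^\varepsilon)_t+q(U^\varepsilon)_x\leqslant\varepsilon\,\eta(U^\varepsilon)_{xx}$. By the Jensen inequality or the uniform bound, $E(U_0^\varepsilon)$ is bounded in $\mathrm L^1_\loc$, so $\eta(U_0^\varepsilon)\to\eta(U_0)$ in $\mathrm L^1_\loc$. Letting $\varepsilon\to0$ gives \eqref{entineq}. \qed

\end{document}
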